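# The Plancherel theorem for wild Hitchin spaces on the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier–Laplace–Nahm transform is a hyperkähler isometry between moduli spaces of irreducible wild harmonic bundles on $\mathbb P^1$. There is no restriction on the rank, the poles, the ramification, the residues or the parabolic weights. As an application, every such space of complex dimension $2$ is isometric to one of an explicit list. Every such space of complex dimension $d>2$ is isometric to one of rank at most $3d$.

## 1. Introduction

Moduli spaces of irregular connections on curves carry hyperkähler metrics [BB]. On $\mathbb P^1$, the Fourier transform relates spaces of different ranks with different singularities. The proposed classification of these spaces [Bo2, Do] rests on the expectation that it preserves their geometry.

### Previous results

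- Bloch and Esnault [BE] proved that the Fourier transform preserves the dimension. Arinkin [Ar1] showed that it identifies isoformal deformations.
- Szabó [Sz1, Sz2] constructed the Nahm transform and proved that it is an isometry in one class of cases: the finite singularities are regular, and $\infty$ is unramified of Poincaré rank one.
- Eper and Szabó [ES] proved isometry for six families of complex dimension $2$, relating rank three and rank two Painlevé systems. They expect it to hold more generally.
- Symplectic isomorphisms were known in special cases, notably the simply-laced case [Bo1]; see also [DH]. The general case is recorded as open in [Do, §1.3].

### Results

A *connection* is an algebraic connection $V$ on $U=\mathbb C\setminus S$, where the finite set $S$ may be enlarged at will. Its *formal type* $\Theta$ is the collection of isomorphism classes of its formal completions $V_p$, $p\in\mathbb P^1$. Let $\mathcal M(\Theta)$ be the moduli space of irreducible connections of formal type $\Theta$. We exclude $V=(\mathcal O,d+c\,dz)$, whose Fourier transform is supported at a point.

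A *weight map* is a $\mathbb Q$-linear map $\varpi:\mathbb C\to\mathbb R$ that is the identity on $\mathbb R$, for example $\operatorname{Re}$. It determines parabolic weights, and hence a hyperkähler manifold $\mathcal M(\Theta,\varpi)$. We call this a *wild Hitchin space*. Every moduli space of irreducible wild harmonic bundles on $\mathbb P^1$ with fixed local data has this form after the Higgs field is multiplied by a phase (§2.2).

**Theorem A.** *For every $\Theta$ and $\varpi$, the Fourier transform*
$$\mathcal F:\mathcal M(\Theta,\varpi)\to\mathcal M(\hat\Theta,\varpi)$$
*is an isometry and is holomorphic for $I$, $J$ and $K$. On harmonic bundles it is the $L^2$ Nahm transform.*

Möbius transformations and twists by rank one connections are isometries, since the metric depends only on the conformal structure and on the endomorphism bundle. Middle convolutions [Ar2] and automorphisms of the Weyl algebra [Di] are composites of twists and Fourier transforms. Moreover, a generic twist by $e^{cz^2}$ followed by $\mathcal F$ removes all finite singularities. This gives the following.

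**Corollary B.** *Every operation of the Katz–Deligne–Arinkin algorithm, and every automorphism of the Weyl algebra, acts by hyperkähler isometries on wild Hitchin spaces of positive dimension. Every such space is isometric to one with a single singular point.*

To state the classification, consider the following local types in rank $r$, each up to a rank one twist.

- $\mathsf T_l$: the sum of $r/l$ copies of a regular singular connection of rank $l$ whose monodromy has a cyclic vector.
- $\mathsf W_s$: the sum of $r/2$ copies of a rank two connection whose two exponential factors have a difference of degree $s>0$.

**Theorem C.** *Let $\mathcal M$ be a wild Hitchin space of complex dimension $d>0$.*

1. *If $d=2$, then $\mathcal M$ is hyperkähler isometric to a space whose singularities are one of*
$$\mathsf T_3^3,\qquad \mathsf T_2\mathsf T_4^2,\qquad \mathsf T_2\mathsf T_3\mathsf T_6,$$
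$$\mathsf T_2^4,\ \ \mathsf T_2^2\mathsf W_1,\ \ \mathsf T_2^2\mathsf W_{1/2},\ \ \mathsf W_1^2,\ \ \mathsf W_1\mathsf W_{1/2},\ \ \mathsf W_{1/2}^2,\ \ \mathsf T_2\mathsf W_2,\ \ \mathsf T_2\mathsf W_{3/2},\ \ \mathsf W_3,\ \ \mathsf W_{5/2}.$$
2. *If $d>2$, then $\mathcal M$ is hyperkähler isometric to a space of rank at most $3d$. For each $d$, finitely many possibilities suffice for the rank, the number of singular points, the degrees of the differences of exponential factors, and the Jordan types.*

In part 1, the first row has ranks $3m,4m,6m$ and the second has rank $2m$. For $m=1$ these are the tame $\tilde E_6,\tilde E_7,\tilde E_8$ spaces and the ten Painlevé families of [PS]. Compare Boalch's conjectural list [Bo2].

On the level of formal types, the reduction in Theorem C was known for Fuchsian connections [Ko, Os], and classification and finiteness results were known for unramified ones [HO]. Arinkin [Ar2, §5.2] announced, without details, that his algorithm classifies the case $d=2$. The recent work [FMSW, Ca] concerns the opposite problem of realizing gravitational instantons as Hitchin spaces.

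### Method

Earlier proofs follow the transform through explicit local models. We avoid this in two ways.

First, isoformal deformations are finite rank perturbations of the operators $z$ and $\partial_z$. The symplectic form is then a trace, which is visibly Fourier invariant (§3). This uses Tate's approach to residues [Ta] and the viewpoint of [Ar1].

Second, the linearized Nahm transform commutes with $I,J,K$ by inspection. The difficulty is to show that it takes values in $L^2$. We deduce this from a Bessel inequality, proved by potential theory on $\mathbb R^4$ (§5). The formal Green's operator identities that we use are classical in the ADHM–Nahm construction [CG, BvB].

## 2. Background

The statements (C1)–(C3) and (H1)–(H2) below are known. Put $\bar S=S\cup\{\infty\}$.

### 2.1 Connections

Let $H^1(V)$ be algebraic de Rham cohomology on $U$, and put
$$H^1_{\rm mid}(V)=\ker\Big(H^1(V)\to\bigoplus_{p\in\bar S}H^1(V_p)\Big).$$
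A smooth form is *Schwartz* if, in an algebraic frame, it decays rapidly at $\bar S$ with all its derivatives.

**(C1)** Tempered currents compute $H^1(V)$. A closed tempered current is exact if and only if it pairs to zero with all closed $V^\vee$-valued Schwartz forms. The classes of closed Schwartz forms make up $H^1_{\rm mid}(V)$. These facts follow from the tempered Dolbeault lemma, duality and Borel's lemma.

**(C2)** The space $\mathcal M(\Theta)$ is a complex manifold with tangent space $H^1_{\rm mid}(\operatorname{End}V)$ [BE, BB]. Its Atiyah–Bott symplectic form is $\omega(a,b)=\int\operatorname{tr}(a\wedge b)$ on Schwartz representatives. For algebraic representatives $a\,dz$ and $b\,dz$, choose $g_p\in\operatorname{End}V_p$ with covariant derivative $a\,dz$. Stokes' theorem gives
$$\omega=2\pi i\sum_{p\in\bar S}\operatorname{Res}_p\operatorname{tr}(g_pb)\,dz.\tag{2.1}$$

Let $A=\mathbb C\langle x,y\rangle/([y,x]=1)$ act on $V$, with $x=z$ and $y$ the covariant derivative. Let $M\subset V$ be the middle extension, which is simple when $V$ is irreducible. For $p\in S$ put $M_p=M\otimes\mathbb C[[z-p]]$. Every $y-\xi$, $\xi\in\mathbb C$, is surjective on $M_p$. Set
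$$\mathbb V=\bigoplus_{p\in\bar S}V_p,\qquad \mathbb M=V_\infty\oplus\bigoplus_{p\in S}M_p .$$
Then $\mathbb M$ is open in $\mathbb V$ for the adic topology, $V\cap\mathbb M=M$, and $V+\mathbb M=\mathbb V$.

The Fourier transform $\hat M$ is $M$ with $\xi=y$ and $\partial_\xi=-x$. It is the middle extension of an irreducible connection $\hat V$.

**(C3)** (Stationary phase, in the form of [Ar1, §§2.3–2.4].) Let $\mathbb M'$ be the quotient of $\mathbb M$ by $\bigoplus_{p\in S}\mathbb C[[z-p]]\cdot\ker(y|V_p)$. The topological $A$-module $\mathbb M'$, together with the map $M\to\mathbb M'$, is functorially the same for $M$ and $\hat M$. Hence $\hat\Theta$ depends only on $\Theta$, and $\mathcal F$ is a bijection that identifies isoformal deformations.

It follows that $\mathcal F$ is biholomorphic. Indeed, in an isoformal family $\mathbb M'$ is locally constant, and $M_s\subset\mathbb M'$ is a holomorphic family of complements to a fixed lattice. Decompose $\mathbb M'$ over the punctures $q$ of $\hat M$, and choose lattices $L_q$ over the completed local rings. For $n\gg0$, the spaces $M_s\cap(\xi^nL_\infty\oplus\bigoplus_{q\ne\infty}L_q)$ form holomorphic vector bundles. They define a holomorphic family of coherent sheaves on $\mathbb P^1$ extending $\hat V_s$, with connection $-x$.

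A first order isoformal deformation $\tilde V$ splits formally, so its middle extension $\tilde M$ is an extension of $M$ by $M$. The differential $d\mathcal F$ is given by the Fourier transform of $\tilde M$.

### 2.2 Harmonic bundles

Let $(E,h)$ be a Hermitian bundle on $U$ with connection $D=\nabla+\phi\,dz+\phi^*d\bar z$, where $\nabla$ is unitary. It is *harmonic* if
$$[D_z,D_{\bar z}]=0,\qquad [D_z,D_z^*]+[D_{\bar z},D_{\bar z}^*]=0,\tag{2.2}$$
where stars denote formal adjoints. These are Hitchin's equations.

The bundle is *wild* if the characteristic polynomial of $\phi$ has rational coefficients. It is *of type $\varpi$* if $\varpi$ vanishes on the residues of all eigenforms of $\phi\,dz$.

We use the following results of Simpson, Sabbah, Biquard–Boalch and Mochizuki; see [Si, Sa, BB] and [Mo, Chapters 7, 8 and §13.4].

**(H1)** Let $E$ be wild of type $\varpi$. Then $|[\phi,\phi^*]|$ is $O(|z-p|^{-2})$ near $p\in S$ and $O(|z|^{-2})$ near $\infty$. The $D^{0,1}$-holomorphic sections of moderate growth form a connection $V$, compatibly with duals and tensor products.

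On a ramified cover of a puncture, with coordinate $t$, the connection $V$ is formally a sum of blocks
$$d+dq+(\mu+N)\frac{dt}t,\qquad q\in t^{-1}\mathbb C[t^{-1}],\qquad Ne_i=e_{i+1}\ \ (1\le i\le l,\ e_{l+1}=0).$$
In a smooth frame asymptotic to the formal one, $h$ is mutually bounded with the diagonal metric
$$|e_i|^2=|t|^{2\varpi(\mu)}\,\big|\log|t|\big|^{\,l+1-2i}.$$

**(H2)** The map $E\mapsto V$ is a bijection from irreducible wild harmonic bundles of type $\varpi$ to irreducible connections, up to isomorphism.

The references allow an arbitrary real weight $\beta$ on each block, with Higgs residue $(\mu-\beta)/2$. Type $\varpi$ means that $\beta=\varpi(\mu)$. The residue theorem then gives every subconnection parabolic degree zero, so stability is irreducibility.

Restricting to type $\varpi$ loses nothing. Given any local data, let $\Lambda$ be the $\mathbb Q$-span of the Higgs residues. For all but countably many $c$ with $|c|=1$, we have $c\Lambda\cap\mathbb R=0$, so some weight map vanishes on $c\Lambda$. The map $\phi\mapsto c\phi$ is an isometry of moduli spaces which fixes $I$ and rotates $J$ and $K$.

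### 2.3 The metric

Write one-forms as $\psi=\psi_1dz+\psi_2d\bar z=(\psi_1,\psi_2)$, with norm $\|\psi\|^2=\int(|\psi_1|^2+|\psi_2|^2)\,d^2z$. Let $\mathcal H(E)$ be the space of $L^2$ one-forms with $D\psi=D^*\psi=0$. We include a proof of the following version of the $L^2$ Poincaré lemma; compare [Sa, Mo].

**Lemma 2.1.** *If $E$ is wild of type $\varpi$, then $\mathcal H(E)\cong H^1_{\rm mid}(V)$. Every closed $L^2$ one-form has the same class in $H^1(V)$ as its orthogonal projection to $\mathcal H(E)$.*

*Proof.* A closed $L^2$ form is the sum of a harmonic form and an element of $\overline{DC_c^\infty}$. The latter is exact by (C1). This proves the second assertion.

For injectivity, let $\psi=Du$ be harmonic with $u$ tempered. By ellipticity of $\bar\partial$, we have $t^nu\in L^2$ near each puncture for some $n$. We claim that
$$u/(|t|\log|t|)\in L^2\quad\text{near each puncture}.\tag{2.3}$$
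Granting this, the cutoffs $\chi(\log|t|/\log\delta)$ with $\delta\to0$ show that $\psi\in\overline{DC_c^\infty}$. Hence $\psi=0$.

In the frame of (H1), $D$ differs from the model by a rapidly decaying term. So it suffices to prove (2.3) for one block.

Suppose $q\neq0$. In an orthonormalized frame, $D=d+dq+O(1/|t|)$. For compactly supported $v$ we have $\|\partial_tv\|=\|\partial_{\bar t}v\|$, and therefore
$$\|q'v\|\le C\|Dv\|+C\|v/t\|.$$
Apply this to $v=\min(1,|t/\delta|^{n'})\chi u$, with $n'$ large and $\chi$ a fixed cutoff of small support. Since $|q'|\ge c|t|^{-2}$, all terms $\|v/t\|$ can be absorbed on the left. Letting $\delta\to0$ gives $q'u\in L^2$.

Suppose $q=0$. On the $k$-th angular Fourier mode, the angular part of $D$ is $i(k+\mu+N)$, and $|N|\to0$. So the part of $u$ with $k+\mu\neq0$ satisfies $u/t\in L^2$. For the remaining mode we may take $\mu=k=0$. With $s=-\log|t|$ we have
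$$\int(|u'|^2+|Nu|^2)\,ds<\infty .$$
The term $Nu$ bounds $\int|u_ie_i|^2s^{-2}ds$ for $i<l$. Hardy's inequality does so for $i=l$, where the weight is $s^{1-l}$. This proves (2.3).

Finally, suppose $\psi\in\mathcal H(E)$ is orthogonal to all closed Schwartz forms. By (C1), $\bar*\psi\in\mathcal H(E^\vee)$ is exact, hence zero. So the projections of closed Schwartz forms span $\mathcal H(E)$, and the image is $H^1_{\rm mid}(V)$. ∎

The tangent space of $\mathcal M(\Theta,\varpi)$ is thus $\mathcal H(\operatorname{End}E)$. The hyperkähler structure of [BB], taken equivariantly in the ramified case as in [ES], consists of the $L^2$ norm and
$$Ja=ia,\qquad K(a_1,a_2)=(a_2^*,-a_1^*),\qquad I=JK.$$
We use only this pointwise description. The map $K$ interchanges closed and coclosed forms, and
$$\omega(a,Ka)=2i\|a\|^2.\tag{2.4}$$

## 3. The symplectic form is a trace

Let $N$ be an $A$-module. A *cocycle* is a pair $(\dot x,\dot y)$ of $\mathbb C$-linear endomorphisms of $N$ with $[\dot y,x]+[y,\dot x]=0$. A *coboundary* is a pair $([x,\gamma],[y,\gamma])$. Cocycles modulo coboundaries form $\operatorname{Ext}^1_A(N,N)$.

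For two cocycles, at least one of which has finite rank, put
$$\Omega(c_1,c_2)=\operatorname{Tr}(\dot x_1\dot y_2-\dot y_1\dot x_2).$$
Suppose $c_1$ has finite rank and $c_2$ is the coboundary of an arbitrary $\gamma$. Then
$$\Omega(c_1,c_2)=\operatorname{Tr}\big(([\dot x_1,y]-[\dot y_1,x])\gamma\big)=0,\tag{3.1}$$
and likewise with the roles reversed. So $\Omega$ is well defined on classes that have finite rank representatives.

**Theorem 3.1.** *Every isoformal deformation of an irreducible $V$ is represented by a finite rank cocycle on $M$, and $\omega=-2\pi i\,\Omega$. Consequently $\mathcal F^*\hat\omega=\omega$.*

*Proof.* Trivialize $V$, of rank $r$. Partial fractions give $\mathbb V=V\oplus L_0$, where
$$L_0=z^{-1}\mathbb C[[z^{-1}]]^r\oplus\bigoplus_{p\in S}\mathbb C[[z-p]]^r .$$
Since $V+\mathbb M=\mathbb V$, we can enlarge $L_0\cap\mathbb M$ by finitely many vectors to a complement $L\subset\mathbb M$ of $V$. Let $P_0,P:\mathbb V\to V$ be the projections along $L_0$ and $L$. Then $P-P_0$ has finite rank, and $P\mathbb M\subset M$.

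The commutators $[P,x]$ and $[P,y]$ vanish on $V$ and on a subspace of finite codimension in $L$. They map $L$ into $P\mathbb M$. So they have finite rank and take values in $M$.

Let $a\,dz$ be an isoformal deformation. Choose $g=(g_p)$ acting on $\mathbb V$ with $[x,g]=0$ and $[y,g]=a$. Subtracting the coboundary of $Pg|_V$ from the cocycle $(0,a)$ on $V$ gives
$$c_a=\big([P,x]g,\ [P,y]g\big).$$
This cocycle has finite rank and takes values in $M$. Its restriction to $M$ defines an extension of $M$ by $M$ which localizes to the given deformation. This extension has no torsion submodule or quotient, so it is $\tilde M$.

Since $c_a$ takes values in $M$, the trace $\Omega(c_a,c_b)$ can be computed on $V$. There, by (3.1), we may replace $c_b$ by $(0,b)$. Since $gb$ commutes with $x$,
$$\Omega(c_a,c_b)=\operatorname{Tr}_{\mathbb V}([P,x]gb)=\operatorname{Tr}_{\mathbb V}([P_0,x]gb).$$
Checking on $V$ and on $L_0$ shows that
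$$[P_0,x]f=-\sum_p\operatorname{Res}_pf_p\,dz\ \in\mathbb C^r\subset V.$$
So the trace is $-\sum_p\operatorname{Res}_p\operatorname{tr}(g_pb)\,dz$, and (2.1) gives $\omega=-2\pi i\,\Omega$.

The Fourier transform leaves the vector space $M$ unchanged and sends $(\dot x,\dot y)$ to $(\dot y,-\dot x)$. This preserves both finiteness of rank and $\Omega$. ∎

## 4. The Nahm transform

Let $E$ be irreducible and wild of type $\varpi$, with connection $V$. Let $\hat U=\mathbb C\setminus\hat S$, where the finite set $\hat S$ contains:

- the singularities of $\hat M$;
- the $\xi$ for which $y-\xi$ is not bijective on $V_\infty$;
- the finite limits at $\infty$ of the eigenvalues of $2\phi$.

For $\zeta\in\mathbb C^2$ put
$$B_1=D_z-\zeta_1,\qquad B_2=D_{\bar z}-\zeta_2,\qquad \xi=2w=\zeta_1+\bar\zeta_2 .$$
Let $Y=\{\zeta:\xi\in\hat U\}$. Write $\partial_j$ and $\bar\partial_j$ for the derivatives in $\zeta_j$ and $\bar\zeta_j$. Inner products are linear in the first variable.

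Define
$$\mathsf dv=(B_1v,B_2v),\qquad \mathsf ev=(-B_2^*v,B_1^*v).$$
A one-form is closed for the twisted connection exactly when $\mathsf e^*\psi=B_1\psi_2-B_2\psi_1=0$. By (2.2), we have $\mathsf e^*\mathsf d=0$ and $\mathsf d^*\mathsf d=\mathsf e^*\mathsf e=:\Delta$. Averaging these two expressions for $\Delta$ gives, for $v\in C_c^\infty$,
$$\langle\Delta v,v\rangle=\|\nabla^\zeta v\|^2+\|(\phi-w)v\|^2+\|(\phi-w)^*v\|^2,\tag{4.1}$$
where $\nabla^\zeta$ is unitary. Norms of sections are taken with the Euclidean area.

By Henrici's inequality, $\phi$ differs by $O(|[\phi,\phi^*]|^{1/2})$ from a normal matrix with the same eigenvalues. By (H1), $\phi$ therefore has moderate growth, and $(\phi-w)^{-1}$ is bounded near $\infty$ for $\zeta\in Y$. Kato's inequality and the Poincaré inequality on a large disc now give $\langle\Delta v,v\rangle\ge c_\zeta\|v\|^2$ with $c_\zeta>0$.

Let $\mathsf H^1$ be the completion of $C_c^\infty$ for the norm $\|Dv\|+\|v\|$, and let $\mathsf H^{-1}$ be its dual. Then $\Delta:\mathsf H^1\to\mathsf H^{-1}$ has an inverse $G$, which depends smoothly on $\zeta\in Y$. The orthogonal projection onto the harmonic forms is
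$$\Pi=1-\mathsf dG\mathsf d^*-\mathsf eG\mathsf e^*.\tag{4.2}$$

Multiplication by the unitary function $u_\zeta=e^{\zeta_2\bar z-\bar\zeta_2z}$ intertwines the operators at $(\xi,0)$ with those at $\zeta$. At $(\xi,0)$ we have the wild harmonic bundle $(E,h,D-\xi\,dz)$, which is of type $\varpi$. By Lemma 2.1, $\Pi$ has finite rank.

Harmonic forms $\psi$ satisfy $|z|^n\psi\in L^2$ for all $n$. Indeed, $\psi=\Pi_{(\xi,0)}f$ for some compactly supported $f$. Then
$$e^{\eta\bar z-\bar\eta z}\psi=\Pi_{(\xi-\bar\eta,\eta)}\big(e^{\eta\bar z-\bar\eta z}f\big)$$
is a smooth $L^2$-valued function of $\eta$, and we differentiate it.

The *Nahm transform* $\hat E$ is the bundle on $\hat U$ with fibres $\operatorname{im}\Pi_{(\xi,0)}$, with the $L^2$ metric and the connection
$$\hat D_{\bar\xi}=\Pi\,\partial_{\bar\xi},\qquad\hat D_\xi=\Pi(\partial_\xi-z).$$
We extend sections of $\hat E$ to $Y$ as $u_\zeta\psi(\xi)$. Then $\hat D_{\bar\xi}=\Pi\bar\partial_1$ and $\hat D_\xi=\Pi\bar\partial_2$.

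**Proposition 4.1.** *$\hat E$ is a wild harmonic bundle of type $\varpi$.*

*Proof.* Put $\psi^\flat=(\psi_2,-\psi_1)$ and $\Pi^\perp=1-\Pi$. For a family of harmonic forms, differentiating $\mathsf d^*\psi=\mathsf e^*\psi=0$ gives
$$\Pi^\perp\bar\partial_j\psi=\mathsf dG\psi_j,\qquad\Pi^\perp\partial_j\psi=\mathsf eG\psi^\flat_j.\tag{4.3}$$
The curvature of the projected connection is
$$\langle F(X,X')\psi,\psi'\rangle=\langle\Pi^\perp X'\psi,\Pi^\perp\bar X\psi'\rangle-\langle\Pi^\perp X\psi,\Pi^\perp\bar X'\psi'\rangle .$$
Since $\mathsf e^*\mathsf d=0$, we get $F(\bar\partial_1,\bar\partial_2)=0$. Also
$$\sum_j\langle F(\partial_j,\bar\partial_j)\psi,\psi'\rangle=\sum_j\langle G\psi_j,\psi'_j\rangle-\sum_j\langle G\psi^\flat_j,\psi'^\flat_j\rangle=0.$$
These are the equations (2.2) for $\hat E$. Its Higgs field is $-Z\,dw$, where $Z=\Pi z\Pi$.

To find the eigenvalues of $Z$, take $\zeta=(w,\bar w)$ and put
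$$D''v=\tfrac12(\mathsf d-\mathsf e)v=\big((\phi-w)v,\nabla_{\bar z}v\big).$$
A form $\alpha$ is $D''$-closed exactly when $(\mathsf d+\mathsf e)^*\alpha=0$. If it is also $L^2$, then $\alpha-\Pi\alpha\in D''\mathsf H^1$ by (4.2). Since $D''$ commutes with $z$ and harmonic forms decay, it follows that $Z^n=\Pi z^n\Pi$.

Let $f$ be a polynomial vanishing to high order on $S$, and put $Q(z,w)=f(z)\det(\phi-w)$. For harmonic $\psi$,
$$Q(z,w)\psi=D''\big(f\operatorname{adj}(\phi-w)\,\psi_1\big).$$
The matrix $f\operatorname{adj}(\phi-w)$ is $O(|z-p|)$ at $p\in S$ and grows polynomially at $\infty$. Inserting cutoffs shows that the right side is orthogonal to the harmonic forms. Hence $Q(Z,w)=0$, and $\hat E$ is wild.

The eigenforms of $\hat E$ are the restrictions of $-z\,dw$ to components of $Q=0$. On a line $z=\text{const}$ this form has no residues. On the other components, $-z\,dw=w\,dz-d(zw)$ has the same residues as the eigenform $w\,dz$ of $E$. So $\hat E$ has type $\varpi$. ∎

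At $\zeta=(w,\bar w)$, the harmonic equations read
$$\nabla_{\bar z}\psi_1=(\phi-w)\psi_2,\qquad \nabla_z\psi_2=(\phi-w)^*\psi_1 .$$
For $|c|=1$ they are invariant under $(\phi,w,\psi_1,\psi_2)\mapsto(c\phi,cw,c\psi_1,\psi_2)$. So the Nahm transform commutes with $\phi\mapsto c\phi$, up to a rotation of the $w$-plane. By §2.2, Theorem A therefore applies to the Nahm transform for arbitrary local data.

## 5. A Bessel inequality

Let $\psi^{(n)}$ be an orthonormal basis of $\hat E_\xi$, measurable in $\xi$. Let $\chi^{(n)}_j(z,\xi)\in E_z$ be the value of $G\psi_j^{(n)}$ at $z$.

**Proposition 5.1.** *For almost every $z$ and all $v\in E_z$,*
$$\int_{\hat U}\sum_{n,j}\big|h\big(v,\chi_j^{(n)}(z,\xi)\big)\big|^2\,d^2\xi\le|v|^2 .$$

*Proof.* We have $\bar\partial_j\Delta=-B_j$ and $\partial_j\Delta=-B_j^*$. Hence
$$\sum_j\partial_j\bar\partial_jG=\sum_jG\big(B_j^*GB_j+B_jGB_j^*-1\big)G=-G(\Pi_{11}+\Pi_{22})G,$$
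where $\Pi_{jj}$ are the diagonal blocks of (4.2).

Fix $f\in C_c^\infty(U,E)$ and put $\Phi(\zeta)=\langle G_\zeta f,f\rangle\ge0$. On $Y\subset\mathbb R^4$ we obtain
$$-\tfrac14\Delta_{\mathbb R^4}\Phi=\rho:=\sum_{n,j}\big|\langle f,u_\zeta\chi_j^{(n)}(\cdot,\xi)\rangle\big|^2\ge0 .$$
The complement of $Y$ is a finite union of real two-planes, which is a closed polar set. So $\Phi$ extends to a nonnegative superharmonic function on $\mathbb R^4$. The Riesz decomposition gives
$$\Phi(\zeta)\ge\frac1{\pi^2}\int_Y\frac{\rho(\zeta')}{|\zeta-\zeta'|^2}\,d^4\zeta' .$$

On the other hand, $\Phi=\sup_v|\langle f,v\rangle|^2/\langle\Delta v,v\rangle$. Let $C$ bound $\phi$ on the support of $f$. For $|w|>C$, (4.1) gives
$$\Phi\le\frac{\|f\|^2}{2(|w|-C)^2}.$$
Let $\zeta=(w,\bar w)\to\infty$, so that $|\zeta|^2=2|w|^2$. Fatou's lemma gives $\int_Y\rho\le\pi^2\|f\|^2$.

Use $(\xi,\zeta_2)$ as coordinates on $Y$. The classical Plancherel theorem in $\zeta_2$ gives
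$$\int_Y\rho=\pi^2\iint\sum_{n,j}\big|h\big(f(z),\chi_j^{(n)}(z,\xi)\big)\big|^2\,d^2z\,d^2\xi .$$
Since $f$ is arbitrary, the proposition follows. ∎

For an $\operatorname{End}E$-valued $L^2$ one-form $a$, define endomorphisms of $\hat E$ by
$$R_j(a)\psi=-\Pi(a\,G\psi_j).$$
Proposition 5.1 gives
$$\sum_j\|R_j(a)\|^2_{L^2(\hat U)}\le\iint\sum_{n,j}|a\chi_j^{(n)}|^2\le\|a\|^2 .$$
Define
$$t_1=R_1(a)+R_2(Ka)^*,\qquad t_2=R_2(a)-R_1(Ka)^*,\qquad Ta=t_2\,d\xi+t_1\,d\bar\xi .$$
Since $K^2=-1$, we have $t_2(Ka)=t_1(a)^*$ and $t_1(Ka)=-t_2(a)^*$. This proves:

**Corollary 5.2.** *$T$ is a bounded complex linear map between the spaces of $L^2$ one-forms, and $TK=KT$.*

Writing $a\wedge\psi=a_1\psi_2-a_2\psi_1$, the definition reads
$$\langle t_j\psi,\psi'\rangle=-\langle aG\psi_j,\psi'\rangle+\langle a\wedge\psi,G\psi'^\flat_j\rangle .\tag{5.1}$$

**Lemma 5.3.** *If $u\in C_c^\infty(\operatorname{End}E)$, then $T(Du)=\hat D(\Pi u\Pi)$.*

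*Proof.* For $a=Du$ we have $aG\psi_j=\mathsf d(uG\psi_j)-u\,\mathsf dG\psi_j$ and $a\wedge\psi=\mathsf e^*(u\psi)$. By (4.3), the right side of (5.1) becomes
$$\langle u\Pi^\perp\bar\partial_j\psi,\psi'\rangle+\langle u\psi,\Pi^\perp\partial_j\psi'\rangle .$$
Differentiating $\langle u\psi,\psi'\rangle$ shows that this equals $\langle[\Pi\bar\partial_j,\Pi u\Pi]\psi,\psi'\rangle$. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *The connection attached to $\hat E$ by (H1) is $\hat V$. If $a$ is a closed $\operatorname{End}E$-valued Schwartz form, then $Ta$ is closed and has class $d\mathcal F[a]$.*

*Proof.* Let $\epsilon^2=0$. Let $\tilde V$ be the algebraic deformation with class $[a]$, and let $\tilde M$ be its middle extension. A smooth gauge transformation of moderate growth identifies $\tilde V$ with $(E[\epsilon],D+\epsilon a)$. We construct a flat isomorphism of moderate growth from the Fourier transform of $\tilde M$ to $(\hat E[\epsilon],\hat D+\epsilon Ta)$.

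*Step 1: a deformed projection.* Let $\tilde\alpha=\alpha+\epsilon\beta$ be an $L^2$ one-form that is closed for $\mathsf d+\epsilon a$. Write $\alpha=\psi+\mathsf dv$, with $\psi=\Pi\alpha$ and $v=G\mathsf d^*\alpha$. Put
$$\gamma=\beta-av,\qquad\tilde\Pi\tilde\alpha=\psi+\epsilon\,\Pi\gamma .$$
We have $\mathsf e^*\beta=-a\wedge\alpha$ and $\mathsf e^*(av)=-a\wedge\mathsf dv$. Hence $\mathsf e^*\gamma=-a\wedge\psi$.

At $\zeta=(\xi,0)$, the vector $\tilde\Pi\tilde\alpha$ depends only on the tempered cohomology class of $\tilde\alpha$. Indeed, suppose $\tilde\alpha=(\mathsf d+\epsilon a)(u+\epsilon u')$. Then $\psi=0$ by Lemma 2.1, and $u-v$ is a tempered flat section. Such a section is algebraic, and it vanishes because $y-\xi$ is injective on $V_\infty$. So $\gamma=\mathsf du'$, and $\Pi\gamma=0$ by Lemma 2.1.

*Step 2: flatness.* For a $C^1$ family $\tilde\alpha(\zeta)$ of closed forms, we claim that
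$$\tilde\Pi\,\bar\partial_j\tilde\alpha=(\Pi\bar\partial_j+\epsilon t_j)\,\tilde\Pi\tilde\alpha.\tag{6.1}$$
By (4.3), $\bar\partial_j\alpha=\Pi\bar\partial_j\psi+\mathsf d(G\psi_j+\bar\partial_jv)$. So the left side of (6.1) is
$$\Pi\bar\partial_j\psi+\epsilon\,\Pi(\bar\partial_j\gamma-aG\psi_j).$$
For a family $\psi'$ of harmonic forms, (4.3) also gives
$$\langle\bar\partial_j\Pi^\perp\gamma,\psi'\rangle=-\langle\gamma,\mathsf eG\psi'^\flat_j\rangle=\langle a\wedge\psi,G\psi'^\flat_j\rangle .$$
Comparing with (5.1) proves (6.1).

*Step 3: algebraic sections.* Fix $m\in\tilde M$ and a large integer $n$. For $\xi\in\hat U$ and $p\in\bar S$ we have $m\in(y-\xi)\tilde V_p$. So there is a vector $u_p$ of Laurent polynomials such that $m-(y-\xi)u_p$ vanishes to order $n$ at $p$.

One bound on the degrees of $u_p$ works for infinitely many $\xi$. With that bound, the condition is a finite linear system depending polynomially on $\xi$. So we may take $u_p$ rational in $\xi$. With cutoffs $\chi_p$ near the punctures, put
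$$\tilde\alpha_\xi=m\,dz-(D+\epsilon a-\xi\,dz)\sum_p\chi_pu_p .$$
This form is closed and rational in $\xi$, and $(1+|z|)\tilde\alpha_\xi\in L^2$.

Put $s_m(\xi)=\tilde\Pi\tilde\alpha_\xi$. Do this for the members of a frame of the Fourier transform of $\tilde M$, enlarging $\hat S$ as necessary. Now apply (6.1) to the family $u_\zeta\tilde\alpha_\xi$. Since $(\partial_\xi-z)\tilde\alpha_\xi$ is cohomologous to $-zm\,dz$, we get
$$(\hat D+\epsilon Ta)s_m=s_{-xm}\,d\xi,\qquad s_{ym}=\xi s_m .$$
So $m\mapsto s_m$ is a flat $\mathbb C[\epsilon]$-linear bundle map.

Modulo $\epsilon$, on the fibre at $\xi$, this map is the composite
$$M/(y-\xi)M\longrightarrow H^1_{\rm mid}(V,D-\xi\,dz)\cong\hat E_\xi .$$
The first arrow is injective, because $y-\xi$ is injective on the torsion module $V/M$. For surjectivity, let $v\in V$ satisfy $v=(y-\xi)v_p$ with $v_p\in V_p$ for each $p\in S$. Choose $u\in V$ with $u\equiv v_p \pmod{M_p}$ for all $p\in S$. Then $v-(y-\xi)u\in M$.

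Hence $m\mapsto s_m$ is an isomorphism. In particular, $Ta$ is closed.

*Step 4: growth.* We have $|s_m|\le\|\alpha\|+\|\beta\|+\|av\|$. The first two terms have moderate growth in $\xi$. For a closed disc $B\subset U$, the Poincaré inequality on the sphere and (4.1) give
$$\|av\|\le C\big(\|d|v|\|+\|v\|_{L^2(B)}\big)\le C\Big(1+\sup_B|(\phi-w)^{-1}|\Big)\|\alpha\|,$$
with $C$ independent of $\xi$.

Given $w_0\in\mathbb C$, choose $B$ on which $\det(\phi-w)$ is a power of $w-w_0$ times a unit, for $w$ near $w_0$. Then the right side has moderate growth as $w\to w_0$. The same holds as $w\to\infty$. So $s_m$ has moderate growth.

Modulo $\epsilon$, this identifies $\hat V$ with the connection of moderate sections of $\hat E$. Now write the transformed deformation as $\hat D+\epsilon\hat a$, with $\hat a$ algebraic. Our isomorphism has the form $1+\epsilon g$ with $g$ moderate. Hence $\hat a-Ta=\hat Dg$. ∎

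*Proof of Theorem A.* By Propositions 4.1 and 6.1 and (H2), $\hat E$ is the harmonic bundle of type $\varpi$ attached to $\hat V$. So $\mathcal F$ is the Nahm transform.

Let $a\in\mathcal H(\operatorname{End}E)$. By Lemma 2.1, we can write $a=a_0+\lim Du_k$ in $L^2$, with $a_0$ closed and Schwartz and $u_k\in C_c^\infty$. By Corollary 5.2 and Lemma 5.3,
$$Ta=Ta_0+\lim\hat D(\Pi u_k\Pi)\quad\text{in }L^2 .$$
Each $\Pi u_k\Pi$ is bounded, so its derivative has class zero. By Lemma 2.1, the class of a closed $L^2$ form depends continuously on the form. So, by Proposition 6.1, $Ta$ is closed and has class $d\mathcal F[a]$.

The same argument applies to $Ka$. Thus $KTa=TKa$ is closed, which means that $Ta$ is coclosed. Hence $Ta$ is the harmonic representative of $d\mathcal F[a]$.

We have shown that $d\mathcal F=T$, which commutes with $I$, $J$ and $K$. Finally, by (2.4) and Theorem 3.1,
$$2i\|Ta\|^2=\hat\omega(Ta,TKa)=\omega(a,Ka)=2i\|a\|^2 .\qquad∎$$

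## 7. Proof of Theorem C

We refine Arinkin's argument for rigid connections [Ar2].

A formal connection $N$ has $\operatorname{rk}N$ exponential factors. Their degrees are its *slopes*, and the sum of the slopes is $\operatorname{irr}N$. Put
$$\delta(N)=\operatorname{rk}N+\operatorname{irr}N-\dim H^0(N).$$
For $V$ irreducible of rank $r\ge2$, we have by [Ar2, §3]:

- **(a)** $d-2=\sum_p\delta(\operatorname{End}V_p)-2r^2$.
- **(b)** $\sum_p\delta(V_p)-2r=\dim H^1_{\rm mid}(V)\ge0$.
- **(c)** $\operatorname{rk}\hat V=\sum_{p\ne\infty}\delta(V_p)+\sum_t\max(t-1,0)$, where $t$ runs over the slopes of $V_\infty$.
- **(d)** For each nontrivial regular formal connection $L$ of rank one at $\infty$, some middle convolution of $V$ has rank $\sum_{p\neq\infty}\delta(V_p)+\delta(\operatorname{Hom}(L,V_\infty))-r$.

A global rank one twist can be prescribed freely at finitely many finite points, together with its exponential factor at $\infty$.

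By Corollary B, we may assume that $V$ has minimal rank in its orbit under twists, Möbius transformations and $\mathcal F$. Assume that $d=2$ or $r>3d$. Then:

> $(*)$ There is no $\lambda>0$ with $r/3-2\le\lambda\le d-2$.

We will show that $V$ is on the list and that $d=2$. This proves part 1 and the rank bound in part 2. The finiteness statement then follows from (a). We ignore points where $V_p$ is a sum of isomorphic rank one connections, since a twist removes them.

### A sum formula

Write $V_p=\bigoplus_NN\otimes U_N$, with $N$ irreducible and $U_N$ unipotent. A *column* is a pair $c=(N,j)$ such that the number $m_c$ of Jordan blocks of $U_N$ of size at least $j$ is positive. Put $n_c=\operatorname{rk}N$ and
$$e_c=r+\frac{\operatorname{irr}\operatorname{Hom}(N,V_p)-m_c}{n_c},\qquad e_p=\min_ce_c,\qquad\kappa=\sum_pe_p-2r .$$
The minimum is attained at a column $(N,1)$, and then $e_p=\delta(\operatorname{Hom}(N,V_p))/\operatorname{rk}N$. We call such an $N$ a *minimizer*.

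We have $\sum n_cm_c=r$ and $\dim H^0(\operatorname{End}V_p)=\sum m_c^2$. So (a) becomes
$$d-2=r\kappa+\sum_p\sum_cn_cm_c(e_c-e_p).\tag{7.1}$$

### Step 1: a local estimate

Call $p$ *ramified* if it has a minimizer $N$ of rank $n\ge2$. Twist so that the slope $s$ of $N$ is not an integer. Its denominator $b$ satisfies $2\le b\le n$.

Put $f(t)=\max(t,1)$ if $s<2$, and $f(t)=2$ if $s>2$. Let $\sigma_p=e_p-\sum_tf(t)$, where the sum is over the slopes of $V_p$.

*Claim. Either $\sigma_p\ge1/3$, or $\sigma_p=0$ and $V_p$ has type $\mathsf W_{1/2}$, $\mathsf W_{3/2}$ or $\mathsf W_{5/2}$.*

Each composition factor $N'$ of $V_p$, of rank $n'$ and slope $s'$, contributes
$$\delta(\operatorname{Hom}(N,N'))/n-n'f(s')$$
to $\sigma_p$. There is one further nonnegative term, which vanishes exactly when $U_N$ is trivial.

If $s'\neq s$, the contribution is $n'(1+\max(s,s')-f(s'))>0$.

If $s'=s$, Galois symmetry shows that the leading terms cancel in at most a fraction $1/b$ of the differences of exponential factors. Put $\theta=1+s(1-1/b)-f(s)$. The contribution is then at least $n'\theta$ if $N'\not\cong N$, and at least $n\theta-1/n$ if $N'\cong N$.

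In the three ranges $s<1$, $1<s<2$ and $s>2$, use $s\ge1/b$, $s\le2-1/b$ and $s\ge2+1/b$ respectively. In each case
$$\theta\ge(b-1)/b^2\ge(n-1)/n^2 .$$
So $N$ contributes at least $(n-2)/n$, and every factor not isomorphic to $N$ contributes a positive amount. This proves the claim for $n\ge3$.

For $n=2$ we have $\sigma_p\in\frac12\mathbb Z$. It vanishes exactly when $V_p=N^{\oplus r/2}$ and $s\le5/2$. The claim follows.

Note that type $\mathsf W_s$ has $e_p=(\lceil s\rceil+1)r/2$.

### Step 2: $\kappa=0$

Suppose there is no ramified point. Twist so that the chosen minimizers are trivial at the finite points and regular at $\infty$. If the one at $\infty$ is trivial, (b) gives $\kappa\ge0$. Otherwise (d) gives a connection of rank $r+\kappa$, so $\kappa\ge0$ by minimality.

Now let $p$ be ramified. We claim that $\kappa\ge\sigma_p$. This is clear if $s>2$. It is also clear if there is a second ramified point, since $e_p\ge r+\sigma_p$ at every ramified point. In the remaining case, move $p$ to $\infty$ and make the other minimizers trivial. Then (c) gives $\operatorname{rk}\hat V=r+\kappa-\sigma_p$, and minimality proves the claim.

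Thus every term of (7.1) is nonnegative, and $(*)$ gives $\kappa<1/3$. By Step 1, all ramified points have type $\mathsf W_s$. So $\kappa$ is an integer, and $\kappa=0$.

### Step 3: the other irregular points

Let $p$ be a point that is not ramified. Twist so that a minimizer is trivial. Put
$$\mu=\dim H^0(V_p),\qquad \tau=\sum_t\min(t,1),$$
where the sum is over the slopes of $V_p$. Then $e_p=r+\operatorname{irr}V_p-\mu$.

We claim that $\tau\le\mu$. If a ramified point exists, then $e_p\le r$, which gives the claim. Otherwise move $p$ to $\infty$ and twist as in Step 2. Then (c) gives $\operatorname{rk}\hat V=r+\mu-\tau$, and the claim follows from minimality.

Suppose the largest slope $s$ of $V_p$ is positive. Let $c$ be a column of slope $s$, with exponential factor $q_c$. Summing over the exponential factors $q$ of $V_p$, we have
$$e_c-e_p=\sum_q\big(\deg(q-q_c)-\deg q\big)+\mu-m_c/n_c .$$

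*Case $s<1$.* Let $R<r$ be the number of slopes equal to $s$. Galois symmetry gives $\sum\deg(q-q_c)\ge s(r-R/2)$, while $\sum\deg q=\tau\le\mu$. Since $n_cs\ge1$, the term of $c$ in (7.1) is at least
$$m_c(r-R/2-m_c).$$
Both factors are at least $1$, because $m_c\le R/2$. So the product is positive and at least $r/2-1$. This contradicts $(*)$.

*Case $s\ge1$.* Let $R$ be the number of slopes that are at least $1$. Then $R\le\tau\le\mu\le r-R$, and
$$e_c-e_p\ge s(r-2R)-(\tau-R)+\mu-m_c/n_c\ge r-R-m_c/n_c .$$
So the term of $c$ in (7.1) is at least $m_c\big(n_c(r-R)-m_c\big)$. If this is positive, it is at least $r/2-1$, which contradicts $(*)$.

Since $n_cm_c\le R\le r-R$, the only remaining possibility is $n_c=1$ and $m_c=R=\mu=r/2$. So $V_p$ has type $\mathsf W_s$.

### Step 4: the regular points

At each remaining point, $V_p$ is regular after a twist, and $e_p=r-\mu_p$ with $\mu_p=\max m_c<r$. Call a column *short* if $m_c<\mu_p$. A short column contributes
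$$m_c(\mu_p-m_c)\ge\mu_p-1>0$$
to (7.1). A point with no short column has type $\mathsf T_{r/\mu_p}$.

By $(*)$, there is no short column when $\mu_p\ge r/3$. Hence $r/2\le e_p<r$ at every regular point.

Recall that $\sum e_p=2r$, and that irregular points have $e_p\in\{r,3r/2,2r\}$. If there is an irregular point, or if there are at least four points, then every regular point has $e_p=r/2$. This gives the second row of the list.

Otherwise there are exactly three points, with $\mu_1\ge\mu_2\ge\mu_3$ and $\mu_1+\mu_2+\mu_3=r$. Since $\mu_1\ge r/3$, it equals $r/3$ or $r/2$. The first case gives $\mathsf T_3^3$.

In the second case $\mu_2<r/2$, so $\mu_2\le r/3$ and $\mu_3\ge r/6$. Two short columns would contribute at least $r/3-2$, which contradicts $(*)$.

Suppose there is exactly one short column. At its point, $\mu$ does not divide $r$. The other of the points $2,3$ has $\mu=r/l$ with $3\le l\le6$. Since $\mu_2+\mu_3=r/2$, this forces $l=5$. Then the short column has $m=r/10$ and contributes $2m^2\ge r/3-2$, which again contradicts $(*)$.

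So there is no short column, and we obtain $\mathsf T_2\mathsf T_4^2$ or $\mathsf T_2\mathsf T_3\mathsf T_6$.

For every type on the list, all terms of (7.1) vanish, so $d=2$. This completes the proof of Theorem C. ∎

## References

- [Ar1] D. Arinkin, *Fourier transform and middle convolution for irregular D-modules*, arXiv:0808.0699.
- [Ar2] D. Arinkin, *Rigid irregular connections on $\mathbb P^1$*, Compos. Math. 146 (2010).
- [BB] O. Biquard, P. Boalch, *Wild non-abelian Hodge theory on curves*, Compos. Math. 140 (2004).
- [BE] S. Bloch, H. Esnault, *Local Fourier transforms and rigidity for D-modules*, Asian J. Math. 8 (2004).
- [Bo1] P. Boalch, *Global Weyl groups and a new theory of multiplicative quiver varieties*, Geom. Topol. 19 (2015).
- [Bo2] P. Boalch, *Wild character varieties, meromorphic Hitchin systems and Dynkin diagrams*, arXiv:1703.10376.
- [BvB] P. Braam, P. van Baal, *Nahm's transformation for instantons*, Comm. Math. Phys. 122 (1989).
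- [Ca] S. Cao, *Periods, isomonodromy, and modularity of ALG/ALG\* gravitational instantons*, arXiv:2611.25623; see also arXiv:2611.25655.
- [CG] E. Corrigan, P. Goddard, *Construction of instanton and monopole solutions and reciprocity*, Ann. Physics 154 (1984).
- [Di] J. Dixmier, *Sur les algèbres de Weyl*, Bull. Soc. Math. France 96 (1968).
- [Do] J. Douçot, *Basic representations of genus zero nonabelian Hodge spaces*, SIGMA 22 (2026), 027.
- [DH] J. Douçot, A. Hohl, *A topological algorithm for the Fourier transform of Stokes data at infinity*, arXiv:2402.05108.
- [ES] M. Eper, Sz. Szabó, *Rank three representations of Painlevé systems*, Part III, arXiv:2509.00418; Part II, arXiv:2512.24083.
- [FMSW] L. Fredrickson, R. Mazzeo, J. Swoboda, H. Weiss, *ALG gravitational instantons and Hitchin moduli spaces, I*, arXiv:2603.17020.
- [HO] K. Hiroe, T. Oshima, *A classification of roots of symmetric Kac–Moody root systems and its application*, in Symmetries, Integrable Systems and Representations, Springer, 2013.
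- [Ko] V. Kostov, *The Deligne–Simpson problem for zero index of rigidity*, in Perspectives of Complex Analysis, Differential Geometry and Mathematical Physics, World Scientific, 2001.
- [Mo] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).
- [Os] T. Oshima, *Fractional calculus of Weyl algebra and Fuchsian differential equations*, MSJ Memoirs 28 (2012).
- [PS] M. van der Put, M.-H. Saito, *Moduli spaces for linear differential equations and the Painlevé equations*, Ann. Inst. Fourier 59 (2009).
- [Sa] C. Sabbah, *Harmonic metrics and connections with irregular singularities*, Ann. Inst. Fourier 49 (1999).
- [Si] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).
- [Sz1] Sz. Szabó, *Nahm transform for integrable connections on the Riemann sphere*, Mém. Soc. Math. Fr. 110 (2007).
- [Sz2] Sz. Szabó, *The Plancherel theorem for Fourier–Laplace–Nahm transform for connections on the projective line*, Comm. Math. Phys. 338 (2015).
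- [Ta] J. Tate, *Residues of differentials on curves*, Ann. Sci. École Norm. Sup. (4) 1 (1968).
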